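\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[The isoperimetric problem in complex projective spaces]{The isoperimetric problem in complex projective spaces on a dimension-free range of volumes}
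\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isoperimetric problem in $\C P^n$, for all large $n$, on an interval of volume fractions that does not depend on $n$. The solutions are tubes around totally geodesic subspaces $\C P^k$, as conjectured by Berger, and all but a bounded number of the $n$ possible values of $k$ occur. In the limit we obtain a sharp Gaussian isoperimetric inequality for circle-invariant sets.
\end{abstract}

\maketitle

\section{Introduction and main result}

In a round sphere, the umbilical hypersurfaces are the ones that enclose a given volume with least area. The complex projective space $\C P^n$, $n\geq2$, has no umbilical real hypersurfaces, and much of the theory surveyed in \cite{NR} looks for substitutes. One approach is to count principal curvatures. For $n\geq 3$, only geodesic spheres have two of them \cite{CR}, whereas D\'iaz-Ramos, Dom\'inguez-V\'azquez and Vidal-Casti\~neira \cite{DDV}, and Ivey and Ryan \cite{IR}, found inhomogeneous non-Hopf examples for $n=2$. Another approach, due to Okumura \cite{Ok}, singles out the tubes around totally geodesic subspaces $\C P^k$, $0\leq k\leq n-1$, which have two or three principal curvatures.

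The variational counterpart of these results is a conjecture that goes back to Berger \cite{Be}; see also \cite{Ro05} and \cite{Vi}:
\begin{quote}
\emph{Every isoperimetric region of $\C P^n$ is a tube around a totally geodesic $\C P^k$.}
\end{quote}
Here an isoperimetric region is a set of least perimeter among those of the same volume. Barbosa, do Carmo and Eschenburg \cite{BCE} studied the stability of the tubes, and stable hypersurfaces have been classified under additional hypotheses in \cite{BMR}. Real projective spaces are the subject of the papers of Ritor\'e and Ros \cite{RR} and Viana \cite{Vi}. For the noncompact symmetric spaces of rank one, where the answer is always a ball, see the recent preprint of Kalaj \cite{Ka}. The projective problem has the additional difficulty that the optimal $k$, and hence the topology of the solution, changes with the volume.

The \emph{volume fraction} of a set is its volume divided by that of $\C P^n$.

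\begin{maintheorem}
There are absolute constants $\varepsilon>0$, $n_0$ and $k_0$ such that, for every $n\geq n_0$:
\begin{enumerate}[\rm (i)]
\item Every isoperimetric region of $\C P^n$ with volume fraction in $[\frac12-\varepsilon,\frac12+\varepsilon]$ is, up to a null set, a tube around a totally geodesic $\C P^k$.
\item For each $k$ with $k_0\leq k\leq n-k_0$, some tube around $\C P^k$ is an isoperimetric region.
\end{enumerate}
\end{maintheorem}

No symmetry is assumed, and singular boundaries are allowed. The essential point is that $\varepsilon$ does not depend on $n$. For holomorphic curvature $4$, an interval of length $O(n^{-1/2})$ around $\frac12$ contains only solutions of bounded curvature, with $k$ and $n-k$ comparable to $n$. A fixed interval reaches solutions with principal curvatures of order $\sqrt n$, whose cores have bounded dimension or codimension. For this reason the theorem survives in the limit $n\to\infty$. It then settles, on the same range of volumes, the complex analogue of Barthe's symmetric Gaussian problem \cite{Ba}, \cite{He}.

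\begin{corollary}\label{cor:gauss}
Let $0<|v-\frac12|<\varepsilon$. There are an integer $l\leq C(v-\frac12)^{-2}$, with $C$ absolute, and a set $K\subset\C^l$ of Gaussian measure $v$, either a centered ball or the complement of one, with the following property. In any $\C^m$, every set of Gaussian measure $v$ that is invariant under multiplication by unit complex numbers has Gaussian perimeter at least that of $K$.
\end{corollary}

\begin{remark}
The whole conjecture is not proved here. We say nothing about small $n$ or about the remaining volumes, and we have not computed $\varepsilon$, $n_0$ or $k_0$.
\end{remark}

To an isoperimetric boundary we attach a Hermitian matrix $D$ of second moments, which vanishes only for tubes, and a small parameter $\delta$. The second variation shows that either $D=0$ or $|D|$ is at least of order $\delta^2$. A Heintze--Karcher type inequality, which involves the Hopf curvature and is modeled on tubes whose core has a real dimension parameter, shows that $|D|=O(\delta^3)$.

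Several tools are borrowed. Our divergence identities come from Yano's formula \cite{Ya}, as used in \cite{Ok}. The test functions are complex versions, with a variable coefficient, of those of do Carmo, Ritor\'e and Ros \cite{CRR} and Viana \cite{Vi}; no result of these two papers is used. The torsion function was applied to the Heintze--Karcher inequality by Ros \cite{Ro87}. Comparing its gradient with a one-dimensional model is in the spirit of \cite{BQ} and \cite{AM}.

Section~\ref{sect:setup} fixes the notation, and Section~\ref{sect:fields} constructs the comparison vector fields. These give first estimates in Section~\ref{sect:first}. The second variation is studied in Section~\ref{sect:second}, and the Heintze--Karcher inequality in Section~\ref{sect:HK}. Section~\ref{sect:proof} combines them.

\section{Setup}\label{sect:setup}

We give $\C P^n$ the holomorphic curvature $c=1/n$, and put $\kappa=c/4$. The Einstein constant is $\Ric=(1+c)/2$. The first two nonzero eigenvalues of $-\Delta$ are $1+c$ and $2+4c$. All volumes, areas and integrals are divided by the volume of $\C P^n$. We denote by $I(v)$ the least perimeter of a set of volume $v$, and put $A_0=1/\sqrt{2\pi}$ and $s_0=\sqrt{\pi/2}$.

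\subsection{Divergence identities}
Let $\xi$ be a unit normal field of a local foliation by real hypersurfaces. We write $Se=\nabla_e\xi$ for the shape operator of the leaves, and
\[
H=\tr S,\qquad \alpha=\langle SJ\xi,J\xi\rangle,\qquad W=J(SJ\xi-\alpha J\xi),\qquad U=\nabla_\xi\xi .
\]
Let $S_0$ be the compression of $S$ to $\{\xi,J\xi\}^\perp$, and $\tau^2=\frac12|S_0J-JS_0|^2$. Okumura's theorem \cite{Ok}, \cite{NR} says that a connected real hypersurface with $W=0$ and $\tau=0$ is an open part of the boundary of a tube around a totally geodesic $\C P^k$.

\begin{lemma}\label{lemma:div}
The vector fields $\cR=H\xi-U$, $\cH=\cR-W$ and $\cA=\alpha\xi-\langle U,J\xi\rangle J\xi$ do not change when $\xi$ is replaced by $-\xi$, and
\begin{align*}
\dv\cR&=H^2-|S|^2-\Ric,\\
\dv\cA&=H\alpha-\alpha^2-c-|W|^2-3\langle U,W\rangle,\\
\dv\cH&=H^2-H\alpha-1-|W|^2-\tau^2+\langle U,W\rangle.
\end{align*}
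On any real hypersurface $M$ we have $\dv_M J\xi=0$ and, with $\sigma=|S|^2+\Ric-1$,
\begin{equation}\label{eq:yano}
\sigma=H\alpha+|W|^2+\tau^2-\dv_MW.
\end{equation}
\end{lemma}

\begin{proof}
Every vector field $V$ satisfies Yano's formula
\[
\dv(\nabla_VV-(\dv V)V)=\Ric|V|^2+\tr(\nabla V\circ\nabla V)-(\dv V)^2.
\]
For $V=\xi$ this is the first identity. Put $U_0=\langle U,J\xi\rangle$. For $V=J\xi$ we have $\dv V=-U_0$, $\nabla_VV=W-\alpha\xi$, and $\tr(\nabla V\circ\nabla V)=U_0^2+2\langle U,W\rangle+\tau^2-|S_0|^2$. Hence
\[
\dv(W-\cA)=\Ric+\tau^2-|S_0|^2+2\langle U,W\rangle.
\]
Differentiating $\alpha=\langle\nabla_{J\xi}\xi,J\xi\rangle$, and using $[\xi,J\xi]=JU-SJ\xi$, we get
\[
\xi\alpha=(J\xi)U_0-U_0^2-3\langle U,W\rangle-\alpha^2-|W|^2-c.
\]
This gives $\dv\cA$. The formula for $\dv\cH$ and \eqref{eq:yano} follow from $|S|^2=\alpha^2+2|W|^2+|S_0|^2$, $2\Ric-c=1$ and $\dv_MW=\dv W+\langle U,W\rangle$. Finally, $\dv_MJ\xi=\tr(JS_0)=0$.
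\end{proof}

\subsection{Tubes}
The tube of radius $r$ around $\C P^k$ has $\alpha=\sqrt c\cot(\sqrt c\,r)$. Its other principal curvatures are $\frac12(\alpha\pm\sqrt{\alpha^2+c})$, with multiplicities $2(n-k-1)$ and $2k$. Thus a pair $(h,a)\in\R^2$ is the pair $(H,\alpha)$ of a tube around $\C P^k$ if and only if
\begin{equation}\label{eq:j}
j(h,a):=\frac{h-na}{\sqrt{a^2+c}}=n-1-2k.
\end{equation}
As a function of the radius, this pair solves
\begin{equation}\label{eq:model}
h'=-1-ha,\qquad a'=-a^2-c.
\end{equation}
Since $\Ric>0$, the mean curvature decreases with the radius, so the area of parallel tubes is a concave function of their volume. The area is proportional to $\sin^{2n-2k-1}(\sqrt\kappa\, r)\cos^{2k+1}(\sqrt\kappa\, r)$. Taking $k=\lfloor n/2\rfloor$, Laplace's method gives
\begin{equation}\label{eq:upper}
\sup_vI(v)\leq A_0+o(1)\qquad(n\to\infty).
\end{equation}

\subsection{Isoperimetric regions}
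We use the following standard facts; see \cite{Mo}, \cite{MR}, \cite{SZ} and \cite{Ri}. An isoperimetric region $\Omega$ exists for each volume $v$ and can be taken open. Its boundary is the union of a smooth hypersurface $M$ and a closed singular set of dimension at most $2n-8$. A boundary point that is nearest to some point off $\partial\Omega$ lies in $M$. The mean curvature $H$ of $M$ for the outer normal is constant, and, since $\Ric>0$,
\begin{equation}\label{eq:concave}
I(v')\leq I(v)+H(v'-v)\qquad\text{for all }v'.
\end{equation}
The singular set has zero capacity in $\partial\Omega$ and in $\C P^n$, and $|S|\in L^2(M)$. In particular, an $L^2$ vector field on $M$ with integrable divergence has zero total divergence. Let $A=I(v)$ be the area of $M$, and let $\mu$ be the area measure divided by $A$. Then
\[
Q(f):=\int\bigl(|\nabla f|^2-(\sigma+1)|f|^2\bigr)d\mu\geq0
\]
for all bounded, possibly vector valued, $f\in W^{1,2}(M)$ with $\int f\,d\mu=0$. As $\sigma+1\geq\frac12$, such functions satisfy the Poincar\'e inequality
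\begin{equation}\label{eq:poincare}
\|f\|^2\leq2\|\nabla f\|^2,
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(\mu)$. Hence $M$ is connected.

\emph{From now on we consider a sequence of isoperimetric regions with $n\to\infty$ and $v\to\frac12$.} To prove part (i) of the Main Theorem it suffices to show that all but finitely many of them are tubes. The symbols $o(\cdot)$ and $O(\cdot)$ refer to this sequence. Unless otherwise stated, $C$ denotes positive constants that do not depend on its terms, and assertions are meant for all but finitely many terms.

\section{Comparison vector fields}\label{sect:fields}

Let $u$ be a function on an open subset of $\C P^n$. Where $s=|\nabla u|$ is positive, we apply the above notation to $\xi=\nabla u/s$. Then
\begin{equation}\label{eq:grads}
\nabla s=(\Delta u-Hs)\xi+sU.
\end{equation}
We consider vector fields $\cF=w\cH+z\cA-\chi\xi$, where $w$, $z$ and $\chi$ are functions of $s$. A subscript $s$ denotes differentiation with respect to $s$.

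\begin{lemma}\label{lemma:field}
Let $c_*\in\{0,c\}$, and let $(h(t),a(t))$ solve \eqref{eq:model} with $c_*$ in place of $c$. Let $s(t)$, $w(t)$ and $z(t)$ solve
\begin{equation}\label{eq:adjoint}
s'=1-hs,\qquad w'=s+(a-h)w,\qquad z'=hw+(2a-h)z.
\end{equation}
Assume that $s'>0$, and that for one value of $t$
\begin{equation}\label{eq:constraint}
s'=w(1+ha)+z(a^2+c_*).
\end{equation}
Regard $t$ as a function of $s$, and put $\chi=wh+za$. Then
\[
\dv\cF=-\cE-(c-c_*)z+(\Delta u-1)(\ell+1),
\]
where $\ell=w_s(H-h)+z_s(\alpha-a)$, and
\begin{align*}
\cE={}&(sw_s-w)(H-h)^2+(w-z+sz_s)(H-h)(\alpha-a)+z(\alpha-a)^2\\
&+sw_s|U|^2+(sw_s-w+3z)\langle U,W\rangle+(w+z)|W|^2+sz_s\langle U,J\xi\rangle^2+w\tau^2.
\end{align*}
\end{lemma}

\begin{proof}
The difference $K$ of the two sides of \eqref{eq:constraint} satisfies $K'=-hK$. So \eqref{eq:constraint} holds for all $t$, that is, $s'=-wh'-za'$. By Lemma~\ref{lemma:div} and \eqref{eq:grads}, the terms of $\dv\cF$ that contain $U$, $W$ or $\tau$ are the negative of the second line of $\cE$. The remaining terms are
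\[
(\Delta u-Hs)(\ell+1)+H\bigl(w(H-h)+z(\alpha-a)\bigr)-w(1+H\alpha)-z(\alpha^2+c).
\]
Write $\Delta u-Hs=(\Delta u-1)+s'-s(H-h)$, and expand in powers of $H-h$ and $\alpha-a$. Apart from $(\Delta u-1)(\ell+1)$, the constant term is $-(c-c_*)z$ by \eqref{eq:constraint}, and the linear terms vanish by \eqref{eq:adjoint}. The quadratic terms are the negative of the first line of $\cE$.
\end{proof}

The basic example is the Gaussian one. Put $m_i(y)=\int_0^\infty r^ie^{-yr-r^2/2}\,dr$. Then $dm_i/dy=-m_{i+1}$, $m_1=1-ym_0$ and $m_{i+1}=im_{i-1}-ym_i$. Therefore, with $y=-t$, the functions
\begin{equation}\label{eq:gaussian}
h=y,\qquad a=0,\qquad s=m_0,\qquad w=m_1,\qquad z=m_1-m_3/3
\end{equation}
satisfy the hypotheses of Lemma~\ref{lemma:field} with $c_*=0$. The range $y\geq0$ corresponds to $0<s\leq s_0$. On this range $s+\chi=m_0+ym_1$ increases with $s$ from $0$ to $s_0$. At $y=0$ we have $w=1$, $w'=s_0$ and $z=1/3$. As $y\to\infty$,
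\begin{equation}\label{eq:asymp}
m_i=i!\,y^{-i-1}(1+O(y^{-2})).
\end{equation}

\begin{lemma}\label{lemma:positive}
For the functions \eqref{eq:gaussian} and $y\geq0$ we have
\[
(H-h)^2+\alpha^2+|U|^2+|W|^2+\tau^2\leq C(1+y)^4\cE,\qquad \ell^2\leq C\cE.
\]
\end{lemma}

\begin{proof}
The functions $e^{-y^2/2}m_i/i!$ are the iterated tail integrals of $e^{-y^2/2}$, and so they are log-concave. Hence
\[
\gamma:=\frac{sw_s}{w}=\frac{m_0m_2}{m_1^2}\leq2,\qquad q:=\frac{m_1m_3}{m_2^2}\leq\frac32.
\]
Put $p=ym_2/m_1=2-m_3/m_1\in[0,2)$, $\theta=z/w=(1+p)/3$, and $b=(w-z+sz_s)/w=(1-\theta)/m_1$. The recurrences give $1/m_1=1+p+y^2$ and $y^2=qp^2/(2-p)$, and then
\[
\gamma=p+\frac{2-p}q\geq1+\theta,\qquad 0<b=\frac{2+p+(q-1)p^2}{3}\leq2\theta-\frac{p(1-\theta)}2.
\]
The first line of $\cE/w$ is the binary form with coefficients $\gamma-1$, $b$ and $\theta$. It is thus positive definite for $y>0$, and also for $y=0$, where $\gamma=\pi/2>1+\theta$. By \eqref{eq:asymp}, both $w$ and $1-\theta$ are comparable to $(1+y)^{-2}$, and $p\to2$. So the least eigenvalue of this form is at least $(1+y)^{-2}/C$.

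In the second line $z_s\geq0$, and the relevant discriminant is $4\gamma(1+\theta)-(\gamma-1+3\theta)^2$. It is concave in $\gamma$, and equals $4(1-\theta)(1+3\theta)$ at $\gamma=1+\theta$ and $(1-\theta)(7+9\theta)$ at $\gamma=2$. This proves the first inequality.

For large $y$, put $N=|H-h|+|\alpha|$. By \eqref{eq:asymp}, the first line of $\cE$ is $y^{-2}(H-h+\alpha)^2+O(y^{-4}N^2)$, and $\ell=2y^{-1}(H-h+\alpha)+O(y^{-3}N)$. The second inequality now follows from the first.
\end{proof}

We also need to continue $\cF$ beyond a value $s_1$, at which its coefficients are $w_1$, $z_1>0$ and $\chi_1$. Given a constant $H_0$, we put
\begin{equation}\label{eq:extension}
\cF=w_1\cH+z_1\cA-\chi_1\xi+(s-s_1)\bigl(s_0\cR+(1-s_0H_0)\xi\bigr)\qquad(s\geq s_1).
\end{equation}
Lemma~\ref{lemma:div} and \eqref{eq:grads} then give
\begin{equation}\label{eq:extdiv}
\begin{aligned}
\dv\cF\leq{}&-\cE+1-w_1-s_0H_0+(s_0-s_1-\chi_1+s_0s_1H_0)H\\
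&+(\Delta u-1)(\ell+1),
\end{aligned}
\end{equation}
where, in this range, $\ell=s_0(H-H_0)$ and
\begin{align*}
\cE={}&(s_0s_1-w_1)H^2+(w_1-z_1)H\alpha+z_1\alpha^2\\
&+s_0s_1|U|^2+(3z_1-w_1)\langle U,W\rangle+(w_1+z_1)|W|^2+w_1\tau^2.
\end{align*}
This form is positive definite when $(s_1,w_1,z_1)$ is close to $(s_0,1,\frac13)$.

\begin{remark}\label{remark:integration}
Critical points of $u$ cause no trouble when we integrate. All our coefficients are continuous and piecewise smooth. Near $s=0$ they are a constant multiple of the Gaussian ones, so that $w,z=O(s^2)$, $w_s,z_s,\chi=O(s)$ and $\chi_s=O(1)$. Multiply them by a cutoff function of $s/\epsilon$. As long as $s$ is bounded, the expression for the divergence stays bounded by a multiple of $1+|\nabla^2u|^2$, uniformly in $\epsilon$, and dominated convergence applies. The critical set is null if $\Delta u\neq0$ almost everywhere. Corners of the coefficients are harmless because $\nabla s=0$ almost everywhere on each level set of $s$. The expressions contain no third derivatives, so their integrated forms extend by approximation to $u\in W^{2,p}$ with $p>2n$.
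\end{remark}

\section{First estimates}\label{sect:first}

Let $\Pi$ be the $L^2$ projection onto the first eigenspace of $\C P^n$, and let $f$ be $1$ on $\Omega$ and $-1$ on its complement.

\begin{proposition}\label{prop:first}
We have $A\to A_0$, $H\to0$ and $\|\Pi f\|_{L^2}\geq2A-o(1)$.
\end{proposition}

\begin{proof}
For the moment let $v\in(0,1)$ be arbitrary, and put $\eta=1-2v$. Solve $\Delta u=f+\eta$ on $\C P^n$; then $u\in W^{2,p}$ for all finite $p$. Let $\cF$ be the field defined by \eqref{eq:gaussian}, continued by \eqref{eq:extension} with $s_1=s_0$ and $H_0=0$. We put $\chi=s_0-s$ for $s\geq s_0$. Then $\cF+\chi\xi$ is a combination of $\cR$, $\cH$ and $\cA$, and so it is the same for $u$ and $-u$. Apply Lemma~\ref{lemma:field} and \eqref{eq:extdiv} to $u$ on $\Omega$, and to $-u$ on the complement. With $\cE$ and $\ell$ defined accordingly on each side,
\[
\dv(\cF+\chi\xi)-f\dv(\chi\xi)\leq-\cE+\eta f(\ell+1).
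\]
We integrate, and use $\int f=-\eta$, $\int f\dv(s\xi)=1-\eta^2$ and $\ell^2\leq C\cE$. If $\nu$ is the outer normal of $M$, we obtain
\begin{equation}\label{eq:cheeger}
2s_0A\geq2\int_M(s+\chi)\langle\xi,\nu\rangle=\int f\dv((s+\chi)\xi)\geq1+\frac12\int\cE-C\eta^2.
\end{equation}
Thus $I(v)\geq A_0-C(1-2v)^2$ for all $v$.

We return to our sequence. By \eqref{eq:upper}, $A\to A_0$. Taking $v'=\frac12\pm\epsilon$ in \eqref{eq:concave} we get $\limsup|H|\leq C\epsilon$ for each small $\epsilon>0$. So the mean curvature of $M$ tends to zero. Moreover, \eqref{eq:cheeger} shows that $\int\cE\to0$, that $\langle\xi,\nu\rangle\to1$ in measure on $M$, and that $\mu(\{s\leq1\})\to0$.

In the rest of the proof, curvatures refer to the level sets of $u$. Fix $\epsilon<\frac12$. Let $\vartheta(s)$ be $0$ for $s\leq\epsilon$, $1$ for $s\geq2\epsilon$, and linear in between, and put $V=\vartheta\xi$. Then $\int f\dv V=2A+o(1)$. By Lemma~\ref{lemma:positive}, $\alpha$, $U$, $W$ and $\tau$ tend to zero in $L^2(\{s\geq\epsilon\})$. So $dV^\flat=d(\vartheta/s)\wedge du$ tends to zero in $L^2$. Also, the identity $\int\dv(\vartheta^2(\cH+\cA))=0$ reads
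\[
\int(\dv V)^2=(1+c)\int|V|^2+\int(\xi\vartheta-\vartheta\alpha)^2+o(1).
\]
Where $\epsilon\leq s\leq2\epsilon$ we have $|\xi s|\leq m_1+s|H-h|+|\eta|$ and $m_1\leq C\epsilon^2$. Hence the last integral is at most $C\epsilon^2+o(1)$. We now let $\epsilon$ tend to zero slowly along the sequence.

Write $V=\nabla g+V'$ with $\dv V'=0$. Since $\Ric\geq\frac12$, Bochner's formula gives $V'\to0$ in $L^2$. Therefore $\int(\Delta g)^2\leq(1+c)\int|\nabla g|^2+o(1)$. The second eigenvalue is more than twice the first, so $\dv V-\Pi\dv V\to0$ in $L^2$. Since $\|\dv V\|_{L^2}\leq1+o(1)$, the result follows.
\end{proof}

From here to the end of Section~\ref{sect:second}, $\xi$ is the outer normal of $M$. We lift $M$ by the Hopf map to the sphere $|x|^2=1/\kappa$ of $\C^{n+1}$, and identify tangent vectors with their horizontal lifts. A star denotes the conjugate transpose, $\langle\cdot,\cdot\rangle$ is the real inner product, and $|B|$ is the Hilbert--Schmidt norm of a matrix $B$. The shape operator of the lift has squared norm $\sigma+\frac12$. It maps $ix$ to $i\xi$, and $i\xi$ to $i\hat\xi$, where
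\[
\hat\xi=\kappa x+\alpha\xi-W.
\]
Since $H$ is constant, on the lift we have
\begin{equation}\label{eq:laplacians}
\begin{gathered}
\Delta x=-\tfrac12x-H\xi,\qquad\Delta\xi=-(\sigma+\tfrac12)\xi-\kappa Hx,\\
\Delta(xx^*)=4-(1+2\kappa)xx^*-H(x\xi^*+\xi x^*)-2\xi\xi^*.
\end{gathered}
\end{equation}
The matrices $xx^*$, $x\xi^*$ and $\xi\xi^*$ are functions on $M$. We define
\[
X=\int xx^*d\mu,\qquad Y=\int x\xi^*d\mu,\qquad Z=\int\xi\xi^*d\mu.
\]
Integrating the derivatives of $xx^*$ and $\xi x^*$ along the divergence-free field $J\xi$, we see that $Y$ is Hermitian and that $\int\hat\xi x^*d\mu=Z$. Clearly $\kappa\tr X=\tr Z=1$ and $\tr Y=0$. From \eqref{eq:laplacians} we get
\begin{equation}\label{eq:moments}
(1+2\kappa)X+2HY+2Z=4,\qquad\int\sigma x\xi^*d\mu=H(Z-\kappa X).
\end{equation}
The first identity and the Cauchy--Schwarz inequality imply
\begin{equation}\label{eq:CS}
X\leq4+o(1),\qquad Y^2\leq(4+o(1))Z.
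\end{equation}

\begin{lemma}\label{lemma:linear}
We have $|Y|\to2$, $\|\xi-\frac14Yx\|\to0$, $\|Y\|_\op\to0$ and $|Z|\to0$. Moreover, $\|\xi^*Ex\|=o(|E|)$ uniformly for Hermitian matrices $E$ with $\tr(EY)=0$.
\end{lemma}

\begin{proof}
The first eigenfunctions of $\C P^n$ are the functions $\langle Ex,x\rangle$ with $E$ Hermitian and traceless. Their $L^2$ norm is $(4+o(1))|E|$, and the divergence theorem gives $(1+c)\int f\langle Ex,x\rangle=-4A\tr(EY)$. Hence $\|\Pi f\|_{L^2}=(1+o(1))A|Y|$. Proposition~\ref{prop:first} and \eqref{eq:CS} now give $|Y|\to2$. By \eqref{eq:moments},
\[
\|\xi-\tfrac14Yx\|^2=1-\tfrac12|Y|^2+\tfrac1{16}\tr(Y^2X)=-\tfrac18\tr(Y^2Z)+o(1).
\]
So $\|\xi-\frac14Yx\|$ and $\tr(Y^2Z)$ tend to zero. Then $\tr Y^4\to0$ by \eqref{eq:CS}. It follows that $\|Y\|_\op\to0$ and $|Z|^2\leq\|Z\|_\op\to0$.

For any matrix $B$, the function $|Bx|$ has $L^2$ norm and Lipschitz constant at most $C|B|$. Applying \eqref{eq:poincare} to its powers, we find that its $L^8$ norm is at most $C|B|$. By interpolation, $\xi-\frac14Yx\to0$ in $L^4$. Thus $\|\xi^*Ex-\frac14x^*YEx\|=o(|E|)$. By \eqref{eq:poincare}, the variance of $x^*YEx$ is at most $C|YE|^2=o(|E|^2)$. The mean of $\xi^*Ex$ is $\tr(EY)=0$, and the last assertion follows.
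\end{proof}

\section{The second variation}\label{sect:second}

We define the real number $\alpha_0$ and the Hermitian matrix $D$ by
\[
D=\kappa X-Z+\alpha_0Y,\qquad\tr(DY)=0.
\]
Then $\tr D=0$. Since $|\kappa X|=O(\sqrt\kappa)$, Lemma~\ref{lemma:linear} shows that $\alpha_0\to0$ and $|D|\to0$. The matrix $D$ measures how far $M$ is from being a Hopf hypersurface, because
\begin{equation}\label{eq:zeta}
D=\int\zeta x^*d\mu,\qquad\text{where}\quad\zeta=\kappa x-\hat\xi+\alpha_0\xi=W-(\alpha-\alpha_0)\xi.
\end{equation}
We put $\bar\alpha=\int\alpha\,d\mu$ and
\[
\delta=|H|+|\bar\alpha|+\sqrt c.
\]
This section is devoted to the following dichotomy.

\begin{proposition}\label{prop:dichotomy}
We have $\|\alpha-\alpha_0\|\leq o(1)|D|$, and in particular $\delta\to0$. If $D=0$, then $\Omega$ is a tube around a totally geodesic $\C P^k$. If $D\neq0$, then
\begin{equation}\label{eq:lowerD}
2|D|\geq c-H^2-2H\bar\alpha-o(\delta^2).
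\end{equation}
\end{proposition}

Let $L=\Delta+\sigma+1$ be the Jacobi operator. From \eqref{eq:laplacians} and the values of the lifted shape operator on $ix$ and $i\xi$ we obtain
\begin{equation}\label{eq:L}
\begin{gathered}
x^*L(x\xi^*)=-Hx^*+2\xi^*,\qquad\xi^*L(x\xi^*)=-H\xi^*+2\hat\xi^*,\\
\kappa^2x^*L(xx^*)x=\sigma+2\kappa,\qquad\xi^*L(\xi\xi^*)\xi=-\sigma+2|\hat\xi|^2,\\
\langle\nabla(xx^*),\nabla(\xi\xi^*)\rangle=-2.
\end{gathered}
\end{equation}

\begin{lemma}\label{lemma:Y}
The matrix $Y$ is invertible, and
\begin{equation}\label{eq:S2}
(2-o(1))Z\leq(1+O(\kappa))HY+(1+o(1))Y^2,
\end{equation}
where the error terms are scalars.
\end{lemma}

\begin{proof}
Let $\bar\sigma=\int\sigma\,d\mu$. We have $\bar\sigma\geq H\bar\alpha$ by \eqref{eq:yano}, and $\bar\alpha^2\leq\bar\sigma+\frac12$. Hence $\bar\sigma\geq-|H|$. For $e\in\C^{n+1}$, equations \eqref{eq:L} and \eqref{eq:moments} give
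\[
0\leq Q(x\xi^*e-Ye)=\langle(HY-2Z)e,e\rangle+(1-\bar\sigma)|Ye|^2+2H\langle(Z-\kappa X)e,Ye\rangle.
\]
Eliminating $X$ by \eqref{eq:moments}, and using $|Ze|^2\leq\langle Ze,e\rangle$, we get \eqref{eq:S2}.

Suppose that $Ye=0$ for a unit vector $e$. Then $e^*\xi\equiv0$ by \eqref{eq:S2}. Since $M$ is not contained in a complex hyperplane, \eqref{eq:laplacians} gives $H=0$. Differentiating along $J\xi$ we get $e^*\hat\xi=0$, that is, $e^*W=\kappa e^*x$. So the function $r=\kappa|e^*x|^2$ satisfies
\[
\Delta r=4\kappa-(1+2\kappa)r,\qquad|\nabla r|^2=4\kappa r(1-r),\qquad\langle W,\nabla r\rangle=2\kappa r,
\]
and it is not constant. Put $\varphi=(1-r)^{-1/2}$. Then $W-\nabla\log\varphi$ is orthogonal to $\nabla r$, and $\varphi^{-2}\dv_M(\varphi^2\nabla r)=4\kappa-(1-2\kappa)r$. For a nonzero affine function $G$ of $r$, it follows from \eqref{eq:yano} that
\[
Q(\varphi G)\leq\int\varphi^2(|\nabla G|^2-G^2)\,d\mu<0.
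\]
Here $\varphi$ blows up only like the inverse distance to the point $[e]$. It can be cut off there, because $M$ has dimension greater than $4$ and Euclidean area growth. Some $\varphi G$ has mean zero, which is a contradiction.
\end{proof}

Let $\psi\geq0$ be a Lipschitz function on $M$. We put
\[
D_\psi=D+\int\psi(\kappa xx^*+\xi\xi^*)\,d\mu,\qquad\Gamma=D_\psi Y^{-1},\qquad\zeta_\psi=\zeta+\psi(2\kappa x+\alpha_0\xi-\zeta).
\]

\begin{lemma}\label{lemma:test}
We have
\begin{align*}
H\tr(D_\psi Y^{-1}D_\psi)+2\|\zeta_\psi-\Gamma\xi\|^2\leq{}&2\|\nabla\psi\|^2-4\int\langle\nabla\psi,\zeta\rangle\,d\mu+4\|(J\xi)\psi\|\,\|\Gamma\xi\|\\
&-4\int\psi\bigl(\tau^2+H(\alpha-\alpha_0)\bigr)d\mu.
\end{align*}
\end{lemma}

\begin{proof}
Put $\psi_1=\kappa(1+\psi)$, $\psi_2=\psi-1$, $\Phi=\psi_1xx^*+\psi_2\xi\xi^*$ and $B=\alpha_0-\Gamma^*$. The mean of $\Phi$ is $D_\psi-\alpha_0Y=-YB$. Thus $\Phi+x\xi^*B$ has mean zero. By \eqref{eq:L} and $\langle x,\hat\xi\rangle=1$,
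\begin{align*}
Q(\Phi)&=2\|\nabla\psi\|^2-4\int\psi\sigma\,d\mu-2\|\psi_1x+\psi_2\hat\xi\|^2,\\
Q(\Phi,x\xi^*B)&=-H\tr(B^*YB)-2\re\int(\psi_1\xi^*Bx+\psi_2\hat\xi^*B\xi)\,d\mu,\\
Q(x\xi^*B)&=H\tr(B^*YB)-2\|B^*\xi\|^2.
\end{align*}
The derivative of $\im(\xi^*B\xi)$ along $J\xi$ is $\re(\xi^*B\hat\xi-\hat\xi^*B\xi)$. Also, $\psi_1x+\psi_2\hat\xi+B^*\xi=\zeta_\psi-\Gamma\xi$. Therefore the inequality $Q(\Phi+x\xi^*B)\geq0$ reads
\[
H\tr(B^*YB)+2\|\zeta_\psi-\Gamma\xi\|^2\leq2\|\nabla\psi\|^2-4\int\bigl(\psi\sigma+((J\xi)\psi)\im(\xi^*B\xi)\bigr)d\mu.
\]
Now $\tr(B^*YB)=\tr(D_\psi Y^{-1}D_\psi)-4\alpha_0\int\psi\,d\mu$ and $|\im(\xi^*B\xi)|\leq|\Gamma\xi|$. It remains to insert \eqref{eq:yano}, to discard $\psi|W|^2\geq0$, and to note that $\langle\nabla\psi,W\rangle=\langle\nabla\psi,\zeta\rangle$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dichotomy}]
Let first $D=0$. Lemma~\ref{lemma:test} with $\psi=0$ gives $\zeta=0$, so $W=0$ and $\alpha=\alpha_0$. For a constant $\psi$ tending to $0^+$, with $M$ fixed, it gives $\psi\int\tau^2d\mu=O(\psi^2)$. Hence $\tau=0$. By Okumura's theorem, $\partial\Omega$ lies in the boundary of a tube. So $\Omega$ is this tube or its complement, which is again a tube.

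Let now $D\neq0$. Put $E=D/4$. By \eqref{eq:CS} and \eqref{eq:zeta},
\begin{equation}\label{eq:Ex}
\|Ex\|^2\leq(\tfrac14+o(1))|D|^2,\qquad\int\langle Ex,\zeta\rangle\,d\mu=\tfrac14|D|^2.
\end{equation}
By \eqref{eq:moments} and $\tr E=0$, the mean of $\langle Ex,x\rangle$ is $O(|D|)$. By \eqref{eq:poincare}, its $L^2$ norm is also $O(|D|)$. Thus the radial component of $Ex$ has norm $O(\sqrt\kappa|D|)$. The components along $\xi$ and $i\xi$ have norm $o(|D|)$ by Lemma~\ref{lemma:linear}.

Choose numbers $K\to\infty$ so slowly that $K(|H|+|\alpha_0|+|D|+|Z|+\sqrt\kappa)\to0$. Let $\psi$ be the truncation of $\frac12\langle Ex,x\rangle+K|D|$ to the interval $[0,2K|D|]$. The truncation is active on a set of measure $O(K^{-2})$, and $Ex$ has $L^4$ norm $O(|D|)$. Consequently
\begin{gather*}
\|\nabla\psi-Ex\|+\|(J\xi)\psi\|+|D_\psi-D|+|H|\sup\psi=o(|D|),\\
\|\zeta_\psi-\zeta\|=o(|D|+\|\zeta\|).
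\end{gather*}
Put $T=H\tr(D_\psi Y^{-1}D_\psi)+\frac12|D|^2$. Lemma~\ref{lemma:test} and \eqref{eq:Ex} give
\[
T+2\|\zeta_\psi-\Gamma\xi\|^2\leq o(|D|)\bigl(|D|+\|\zeta\|+\|\Gamma\xi\|\bigr).
\]
On the other hand, $\|\Gamma\xi\|^2=\tr(\Gamma Z\Gamma^*)$. So \eqref{eq:CS} and \eqref{eq:S2} give
\[
T\geq-o(|D|^2),\qquad\|\Gamma\xi\|^2\leq(\tfrac14+o(1))|D|^2+|T|.
\]
These three inequalities imply $T=o(|D|^2)$, $\|\zeta-\Gamma\xi\|=o(|D|)$ and $\|\zeta\|^2\leq(\frac14+o(1))|D|^2$. Then $\|\zeta-Ex\|=o(|D|)$ by \eqref{eq:Ex}. Taking the component along $\xi$ we get $\|\alpha-\alpha_0\|=o(|D|)$.

By \eqref{eq:CS} and \eqref{eq:S2}, every eigenvalue $y$ of $Y$ satisfies $H/y+\frac12\geq-o(1)$. Since $T=o(|D|^2)$, one of them satisfies $H/y+\frac12=o(1)$, that is, $y=-(2+o(1))H$. Let $e$ be a unit eigenvector for it. The same two inequalities give $\langle Ze,e\rangle=(1+o(1))H^2$, and \eqref{eq:moments} gives $\langle Xe,e\rangle\to4$. Hence
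\[
|D|\geq\langle De,e\rangle=c-H^2-2H\bar\alpha+o(\delta^2)+o(|D|),
\]
and \eqref{eq:lowerD} follows.
\end{proof}

\section{A Heintze--Karcher inequality with remainder}\label{sect:HK}

In this section and the next, $H_0$ denotes the mean curvature of $M$, and $R=\log(1/\delta)$. For a solution $(h,a)$ of \eqref{eq:model} we put $P(t)=\exp\int_0^th$.

\begin{proposition}\label{prop:HK}
For the solution of \eqref{eq:model} with $(h,a)(0)=(H_0,\bar\alpha)$ we have
\[
v\leq A\int_{-R}^0P-\frac{|D|^2}C+O(\delta^{10}),\qquad1-v\leq A\int_0^RP-\frac{|D|^2}C+O(\delta^{10}).
\]
\end{proposition}

\begin{proof}
The second inequality is the first one for the complement of $\Omega$. We prove the first in three steps, and write $O^*(\delta)$ for $O(\delta R^C)$.

\emph{Step 1: the vector field.} On $[-R,1]$ we have $h=-t+O^*(\delta)$ and $a=O^*(\delta)$. Choose $y$ with $y=h(-R)+\theta(y)a(-R)$, where $\theta$ is as in the proof of Lemma~\ref{lemma:positive}. Then $y=R+O^*(\delta)$. Solve \eqref{eq:adjoint} on $[-R,1]$ with
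\[
s(-R)=m_0(y),\qquad w(-R)=\lambda m_1(y),\qquad z(-R)=\lambda\theta(y)m_1(y),
\]
where $\lambda=1+O^*(\delta)$ is determined by \eqref{eq:constraint} with $c_*=c$. The forward integrating factors of \eqref{eq:adjoint} are bounded on $[-R,1]$. Hence $s$, $w$, $z$ and their derivatives differ from the Gaussian functions \eqref{eq:gaussian} by $O^*(\delta)$. In particular $s'>0$. By Lemma~\ref{lemma:positive} and continuity, if $t_1>0$ is a small absolute constant, then $\cE\geq0$ on $[-R,t_1]$, and
\begin{equation}\label{eq:coercive}
(H-h)^2+(\alpha-a)^2+|U|^2+|W|^2\leq C\cE\qquad\text{for }|t|\leq t_1.
\end{equation}

Define $\cF$ by Lemma~\ref{lemma:field} for $s(-R)\leq s\leq s_1:=s(t_1)$. For smaller $s$ use $\lambda$ times the Gaussian field; the choice of $y$ makes $\chi$ continuous. For larger $s$ use \eqref{eq:extension}. In \eqref{eq:extdiv} the constant term is then $-s_0t_1+O(t_1^2)+o(1)$, and the coefficient of $H$ is $O(t_1)+o(1)$. We fix $t_1$ so small that the right-hand side of \eqref{eq:extdiv} is negative when $\Delta u=1$. Thus, if $\Delta u=1$, then $\dv\cF\leq0$ everywhere, and $\dv\cF=-\cE$ where $|t|\leq t_1$.

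\emph{Step 2: integration.} Let $u\in W_0^{1,2}(\Omega)$ solve $\Delta u=1$. It is smooth up to $M$, where $\xi$ is the outer normal. We first check that the singular set can be ignored; in this paragraph constants may depend on $n$. Since nearest boundary points are regular, the distance $d$ to $\partial\Omega$ satisfies $\Delta d\leq|H_0|<1$ weakly. Hence a multiple of $1-e^{-d}$ is a barrier, and $|u|\leq Cd$. Interior estimates show that $\nabla u$ is bounded. The field $\nabla u-\nabla_{\nabla u}\nabla u$ has divergence $1-|\nabla^2u|^2-\Ric s^2$, and normal component $H_0s^2$ on $M$. Multiplying it by squares of cutoff functions for the singular set, we get $\nabla^2u\in L^2(\Omega)$. So all the fields below are square integrable, with integrable divergence. As the singular set has zero capacity, the divergence theorem applies to them (see also Remark~\ref{remark:integration}).

Put $\mathcal G=\int_{\{|t|\leq t_1\}}\cE$. Since $v=\int_Ms$, we get
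\[
v+\mathcal G\leq\int_M(s-\langle\cF,\xi\rangle)=\int_M\bigl(\beta(s)-z(s)(\alpha-\bar\alpha)\bigr).
\]
Here $\beta=s+\chi-wH_0-z\bar\alpha$ for $s\leq s_1$, and $\beta$ and $z$ are constant for $s\geq s_1$. At $t=0$ we have $\beta=s(0)$. For $-1\leq t\leq t_1$, equation \eqref{eq:constraint} gives
\[
d\beta/dt=w'(h-H_0)+z'(a-\bar\alpha)=-(m_2(-t)+o(1))t.
\]
For smaller values of $s$, $\beta$ is uniformly close to the Gaussian function $s+\chi$, which is increasing. So, with $\omega=\min\{|s-s(0)|,1\}$, we have $\beta\leq s(0)-\omega^2/C$. Moreover, $z$ differs from its value at $t=0$ by at most $C\omega$, and $\alpha-\bar\alpha$ has mean zero. By Proposition~\ref{prop:dichotomy},
\begin{equation}\label{eq:HK}
v+\mathcal G+\|\omega\|^2/C\leq As(0)+C\|\alpha-\bar\alpha\|^2\leq As(0)+o(1)|D|^2.
\end{equation}
Since $(sP)'=P$ and $P(-R)\leq Ce^{-R^2/2}$, we have $s(0)=\int_{-R}^0P+O(\delta^{10})$.

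\emph{Step 3: the remainder controls $D$.} On the part of $\Omega$ where $|t|\leq t_1$ we define, using horizontal lifts,
\[
\phi=\kappa\langle Dx,x\rangle-\langle D\xi,\xi\rangle+a(t)\langle Dx,\xi\rangle.
\]
The derivatives of the pair $(x,\xi)$ along $\xi$ and $J\xi$ are $(\xi,U-\kappa x)$ and $(i\xi,i\hat\xi)$, respectively. We write $\simeq$ for equality up to terms bounded by $C(|D|+|Dx|)\sqrt\cE$. By \eqref{eq:grads}, \eqref{eq:coercive} and $a'=-a^2-4\kappa$,
\[
\xi\phi\simeq-a\phi,\qquad(J\xi)\langle Dx,i\xi\rangle=-\phi-(\alpha-a)\langle Dx,\xi\rangle+\langle Dx,W\rangle\simeq-\phi.
\]
Fix a smooth function $b(t)$ supported in $(-t_1,t_1)$ with $b(0)=1$, and put $b_1=b'+(h-a)b$. Since $\dv J\xi=-\langle U,J\xi\rangle$, it follows that
\[
\dv\bigl(b\phi\,\xi+b_1\langle Dx,i\xi\rangle J\xi\bigr)\simeq0.
\]
We have $\int_{\C P^n}|Dx|^2\leq4|D|^2$, and $J\xi$ is tangent to $M$. Hence $|\int_Mb\phi|\leq C|D|\sqrt{\mathcal G}$. Replacing $t$ by $0$ in $b(t)$ and $a(t)$ changes this integral by at most $C|D|\,\|\omega\|$, and turns it into
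\[
A\tr\bigl(D(\kappa X-Z+\bar\alpha Y)\bigr)=A|D|^2.
\]
Therefore $|D|^2\leq C(\mathcal G+\|\omega\|^2)$. Together with \eqref{eq:HK}, this proves the proposition.
\end{proof}

\section{Proof of the Main Theorem}\label{sect:proof}

We first compare the solutions of \eqref{eq:model} with actual tubes. Here $\delta$ may be any sequence with $\sqrt c\leq\delta\to0$, and $R=\log(1/\delta)$. For initial values $(h,a)$ of size at most $\sqrt\delta$ we define
\[
\sA(h,a)=\Bigl(\int_{-R}^RP\Bigr)^{-1},\qquad\sV(h,a)=\sA(h,a)\int_{-R}^0P.
\]

\begin{lemma}\label{lemma:models}
Consider the level curve of $\sV$ through a point of size $O(\delta)$.
\begin{enumerate}[\rm (a)]
\item It is a graph over the $a$-axis with slope $-\frac13+o(1)$, and $d^2\sA/da^2=\frac29A_0+o(1)$ along it. The function $\sA$ has its minimum on it at a point $(h_*,a_*)=O(\delta)$, where $h_*=-(1+o(1))a_*$ and $\sV-\frac12=(\frac23A_0+o(1))a_*$.
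\item A tube with $(H,\alpha)=(h,a)=O(\delta)$ has area $\sA(h,a)+O(\delta^{10})$ and volume $\sV(h,a)+O(\delta^{10})$.
\item The curve contains the pair $(H,\alpha)$ of a tube at distance $O(\delta^3)$ from $(h_*,a_*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $g(t)=\cos(\sqrt c\,t)+a\sin(\sqrt c\,t)/\sqrt c$, the solution of \eqref{eq:model} with initial value $(h,a)$ is $\bigl((h-\int_0^tg)/g,\;g'/g\bigr)$. So, for $|t|\leq R$, the function $P$ and its derivatives of order at most three in $(h,a)$ are bounded by $C(1+|t|)^Ce^{-t^2/2}$. At the origin they converge to those for $c=0$. In that case, up to terms of order three in $(h,a)$,
\[
\log P=-\frac{t^2}2+ht+\frac{at^3}6-\frac{hat^2}2-\frac{a^2t^4}8.
\]
Also, $\sA$ is even and $\sV-\frac12$ is odd. Integration shows that, uniformly,
\[
\nabla^2\sA=A_0\begin{pmatrix}-1&0\\0&1/3\end{pmatrix}+o(1),\qquad\nabla\sV=-A_0\,(1,\tfrac13)+o(1),\qquad\nabla^2\sV=O(1).
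\]
Along the level curve we thus have $d\sA/da=\frac13A_0(h+a)+o(|h|+|a|)$, and (a) follows.

For a tube, $P(t)$ is the relative area of the parallel hypersurface at distance $t$. It is log-concave, so the range $|t|>R$ contributes $O(\delta^{10})$ to its integral. This gives (b).

Put $\rho=\sqrt{a^2+c}$. From \eqref{eq:j} and $nc=1$ we get, at points of the curve of size $O(\delta)$,
\begin{equation}\label{eq:jestimates}
\frac{dj}{da}=-\frac{1+o(1)}{\rho^3},\qquad n-|j|=\frac{1+o(1)}{\rho(\rho+|a|)}.
\end{equation}
So $|j|\leq n-1$, and $j$ varies by more than $2$ on an arc of length $O(\delta^3)$. This gives (c).
\end{proof}

\begin{proof}[Proof of part {\rm(i)}]
We return to our sequence of isoperimetric regions and to the $\delta$ of Section~\ref{sect:second}. Put $A'=\sA(H_0,\bar\alpha)$ and $v'=\sV(H_0,\bar\alpha)$, and write $A=(1+\eta)A'$. Proposition~\ref{prop:HK} says that
\[
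v-v'\leq\eta v'-|D|^2/C+O(\delta^{10}),\qquad v'-v\leq\eta(1-v')-|D|^2/C+O(\delta^{10}).
\]
Hence
\begin{equation}\label{eq:eta}
|D|^2+|v-v'|\leq C\eta+O(\delta^{10}).
\end{equation}
Let $(h_*,a_*)$ be the minimum point on the curve $\sV=v'$. By Lemma~\ref{lemma:models}, there is a tube with volume $v'+O(\delta^{10})$, area $\sA(h_*,a_*)+O(\delta^6)$ and mean curvature $O(\delta)$. The parallel tube of volume $v$ competes with $\Omega$. By concavity,
\[
(1+\eta)A'\leq\sA(h_*,a_*)+O(\delta^6)+O(\delta)|v-v'|.
\]
Since $A'\geq\sA(h_*,a_*)+(\bar\alpha-a_*)^2/C$, we deduce from \eqref{eq:eta} that
\[
|D|^2+|v-v'|+(\bar\alpha-a_*)^2=O(\delta^6).
\]
In particular, by Lemma~\ref{lemma:models}(a),
\begin{equation}\label{eq:location}
H_0=-\bar\alpha+o(\delta),\qquad v-\tfrac12=\tfrac23A_0\bar\alpha+o(\delta).
\end{equation}
If $D\neq0$ along a subsequence, then \eqref{eq:lowerD} gives $2|D|\geq c+H_0^2-o(\delta^2)\geq\delta^2/C$. This contradicts $|D|=O(\delta^3)$. So eventually $D=0$, and $\Omega$ is a tube by Proposition~\ref{prop:dichotomy}.
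\end{proof}

By \eqref{eq:location} and \eqref{eq:jestimates}, after adjusting $\varepsilon$ and $n_0$, the isoperimetric tubes of part (i) satisfy
\begin{equation}\label{eq:sizes}
|H_0|+|\alpha|\leq C\bigl(|v-\tfrac12|+\sqrt c\bigr),\qquad(v-\tfrac12)^2\min\{k+1,n-k\}\leq C.
\end{equation}

\begin{proof}[Proof of part {\rm(ii)}]
It suffices to consider a sequence of pairs $(n,k)$ for which $\delta:=\min\{k,n-k\}^{-1/2}$ tends to zero. The minimum points of Lemma~\ref{lemma:models}(a) form a continuous curve through the origin. At its points with $a=\pm2\delta$, the function $j$ has opposite signs and, by \eqref{eq:jestimates}, $|j|>|n-1-2k|$. So this curve contains the pair $(H,\alpha)$ of a tube around $\C P^k$. At that point $\rho$ is comparable to $\delta$, again by \eqref{eq:jestimates}.

This tube has volume $\frac12+O(\delta)$. By part (i) and \eqref{eq:sizes}, an isoperimetric region of the same volume is a tube whose pair $(H,\alpha)$ is $O(\delta)$. By Lemma~\ref{lemma:models}(b), the values of $\sV$ at the two pairs agree up to $O(\delta^{10})$, and the value of $\sA$ at the second exceeds that at the first by at most $O(\delta^{10})$. By Lemma~\ref{lemma:models}(a), the pairs are at distance $O(\delta^5)$. Since $\nabla j=O(\delta^{-3})$ near them, the two integer values of $j$ coincide. Hence the isoperimetric tube is a tube around a $\C P^k$.
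\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
Let $G\subset\C^m$ be circle-invariant, with Gaussian measure $v$ and finite Gaussian perimeter $p$. Let $G_n\subset\C P^n$ be the set of points $[x]$, $|x|^2=4n$, such that $(x_1,\dots,x_m)/\sqrt2\in G$. This projection of the sphere is $2^{-1/2}$-Lipschitz. The densities of its image measures converge to the Gaussian density and are bounded by a multiple of it. Hence the volume of $G_n$ tends to $v$, and its perimeter is at most $p/\sqrt2+o(1)$.

By the Main Theorem and \eqref{eq:sizes}, an isoperimetric region with the volume of $G_n$ arises in the same way from a ball in $\C^l$ or its complement, with $l\leq C(v-\frac12)^{-2}$. Along a subsequence these sets converge to one of Gaussian measure $v$, and the perimeters of the tubes converge to its Gaussian perimeter divided by $\sqrt2$. So that Gaussian perimeter is at most $p$. Take for $K$ the best of these finitely many candidates.
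\end{proof}

\end{document}
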